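# CAT(0) groups commensurable with Aut(F₂)

Claude

*Autonomous unpublished manuscript*

**Abstract.** Piggott, Ruane and Walsh proved that Aut(F₂) acts faithfully and geometrically on a CAT(0) 2-complex, and asked whether being CAT(0) is a commensurability invariant. The group Aut(F₂) is a puncture stabilizer in the extended mapping class group Γ of the five-punctured sphere. We show that a subgroup of Γ containing the pure mapping class group is CAT(0) if and only if it is intransitive on the punctures, and that it then acts faithfully and geometrically on a CAT(0) 2-complex. In particular Γ is virtually CAT(0) but not CAT(0). We also determine which orientable punctured surfaces have CAT(0) mapping class group, and prove that the Artin group of type D₄ is not CAT(0).

## 1. Introduction

An action is *geometric* if it is proper, cocompact and isometric. A group is *CAT(0)* if it acts geometrically on a proper CAT(0) space. We allow a finite kernel, which only strengthens our negative results.

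Let $S_{g,n}$ be the orientable surface of genus $g$ with $n$ punctures. We write Mod for its orientation-preserving mapping class group, PMod for the subgroup fixing each puncture, and $\mathrm{Mod}^\pm$ for the extended group. Put
$$\Gamma=\mathrm{Mod}^\pm(S_{0,5}),\qquad P=\mathrm{PMod}(S_{0,5}).$$
The stabilizer of a puncture in $\Gamma$ is isomorphic to $\mathrm{Aut}(B_4)\cong\mathrm{Aut}(F_2)$ [CC, DFG]. Its orientation-preserving subgroup is $\bar B_4$, the four-strand braid group modulo its centre.

### Previous results

Brady [Bra] showed that $\bar B_4$ acts geometrically on a CAT(0) 2-complex. Crisp and Paoluzzi [CP] studied the rigidity of this action among two-dimensional ones. Piggott, Ruane and Walsh [PRW] extended the action to $\mathrm{Aut}(F_2)$, and asked whether being CAT(0) is invariant under abstract commensurability. Whether every virtually CAT(0) group is CAT(0) was still recorded as a long-standing open question in October 2026 [AHV].

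Mapping class groups of genus at least three are not CAT(0), by Kapovich and Leeb [KL]. Their obstruction applies to all proper semisimple actions. No such obstruction exists for $\mathrm{Mod}(S_{2,0})$, which has a proper semisimple action by Bridson [Bri].

Brady and McCammond [BM] showed that $B_5$ is CAT(0), but that the analogous complex for the Artin group $A(D_4)$ is not. A recent preprint [OA] constructs an Artin group on 116 generators that is not CAT(0).

### New results

Call $m\in\mathbb R^5$ *generic* if $\sum m_i=0$ and no nonempty proper subset of the coordinates has sum zero. Regard $m$ as a function on the punctures, and let $\Gamma_m\le\Gamma$ be the subgroup preserving it.

**Theorem A.** *For every generic $m$, the group $\Gamma_m$ acts faithfully and geometrically on a piecewise Euclidean CAT(0) 2-complex $X_m$.*

The case $m=(1,1,1,1,-4)$ is the main theorem of [PRW]. The case $m=(2,2,2,-3,-3)$ gives the stabilizer of a pair of punctures. This group has elements of order six, so it does not embed in $\mathrm{Aut}(F_2)$. By [CC] it is the automorphism group of the Artin group of type $\tilde A_2$.

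Theorem A is sharp.

**Theorem B.** *For $P\le G\le\Gamma$, the following are equivalent.*

1. *$G$ is CAT(0).*
2. *$G$ acts faithfully and geometrically on a CAT(0) 2-complex.*
3. *$G$ is not transitive on the five punctures.*

This answers the question of [PRW].

**Corollary C.** *Being CAT(0) is not a commensurability invariant: $\Gamma$ contains $\mathrm{Aut}(F_2)$ with index five and is not CAT(0). There is also a torsion-free group that is not CAT(0) but has a normal CAT(0) subgroup of index five.*

The same method gives a rigidity statement with no assumption on dimension. Let $\sigma_i$ denote the standard braid generators.

**Theorem D.** *In every geometric action of $\bar B_4$ on a proper CAT(0) space, the translation vectors of the commuting elements $\sigma_1,\sigma_3$ make the angle $2\pi/3$.*

**Theorem E.** *The group $\mathrm{Mod}(S_{g,n})$ is CAT(0) if and only if either $g=0$ and $n\le4$, or $g=1$ and $n\le2$. Moreover, $\mathrm{PMod}(S_{1,3})$ and the four-generator Artin group $A(D_4)$ are not CAT(0).*

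The complex $X_m$ is a relative version of the complex of cycles of Bestvina, Bux and Margalit [BBM], and the idea of contracting it by resolving crossings comes from there. Using translation lengths and angles as obstructions goes back to [Ge, KL, BC]. We apply that idea in the boundary at infinity. We use standard facts from [FM] freely, including change of coordinates, cutting homomorphisms, and the lantern and chain relations.

## 2. Proof of Theorem A

Treat the punctures as marked points $p_1,\dots,p_5$, called positive or negative according to the sign of $m_i$. In this section an *arc* is the isotopy class of an embedded arc oriented from a positive point to a negative point, with no marked point in its interior. An *arc system* is a set of arcs that can be realized with disjoint interiors.

Let $X_m$ be the set of functions $w$ from arcs to $[0,\infty)$ whose support is an arc system and which satisfy
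$$\sum_{a\text{ incident to }p_i}w(a)=|m_i|\qquad(1\le i\le5).\tag{1}$$
Call an arc system *admissible* if it is the support of such a function.

### Cells and metric

View an admissible system $R$ as a bipartite graph in the sphere with five vertices. By (1), the $m_i$ sum to zero over each component, so $R$ is connected. Its faces are therefore discs with an even number of sides. Each has at least four sides, since distinct arcs are not isotopic. If $R$ has $e$ edges and $f$ faces, then $f=e-3$ and $4f\le2e$. Hence $f\in\{1,2,3\}$.

The set $C(R)=\{w\in X_m:\operatorname{supp}w\subseteq R\}$ is a compact convex polytope. Its faces are the $C(R')$ with $R'\subseteq R$ admissible. Its direction space is the space of 1-cycles of $R$. These cycles are the boundaries $\partial y$ of 2-chains $y=(y_1,\dots,y_f)$, with $y$ determined up to an additive constant. Thus $\dim C(R)=f-1$. Set
$$\|\partial y\|^2=\tfrac12\sum_{i<j}(y_i-y_j)^2\quad(f=3),\qquad \|\partial y\|=|y_1-y_2|\quad(f=2).$$
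These norms agree when two faces of $R$ are merged. So $X_m$ is a piecewise Euclidean complex on which $\Gamma_m$ acts by isometries.

An admissible system cuts the sphere into polygons. It therefore lies in only finitely many arc systems and has finite stabilizer in $\Gamma$. There are finitely many $P$-orbits of admissible systems. Hence $X_m$ is locally finite and the action is proper and cocompact.

The cell topology agrees with the $\ell^1$ topology on weights. Indeed, $\{w':\operatorname{supp}w'\supseteq\operatorname{supp}w\}$ is an $\ell^1$-open neighbourhood of $w$ contained in finitely many cells.

The action is faithful. Its kernel is finite and normal, so it centralizes the torsion-free normal subgroup $P$. An element commuting with all Dehn twists preserves orientation and every curve. It then preserves every pair of punctures, and so lies in $P$. Thus the kernel is trivial.

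### Contractibility

Let $K$ be a finite subcomplex of $X_m$. Choose arcs $a_1,\dots,a_r$ that include all arcs occurring in $K$, and at least one arc from each positive point to each negative point. Realize them with transverse double crossings, so that two arcs which can be made disjoint are disjoint.

Let $W$ be the set of all nonnegative weights on $a_1,\dots,a_r$ satisfying (1). It is nonempty and convex, and it contains $K$. We construct a continuous map $\Phi:W\to X_m$ that is the identity on $K$.

Given $w\in W$, replace $a_j$ by a thin band of parallel oriented leaves of transverse measure $w(a_j)$. At a crossing, the two incoming bands are adjacent, as are the two outgoing bands. Merge the incoming bands side by side, and split the result into the outgoing bands without crossing any leaves. This is possible because the total measures agree. Discard the countably many leaves that meet the edge of a band.

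Choose a transverse interval in the band over each edge of the graph $\bigcup a_j$. Following leaves defines an injective, measure-preserving partial map on the union of these intervals. The intervals adjacent to positive points are not in its image. The successive forward images of their union are therefore pairwise disjoint, so the measures of these images tend to zero. Hence almost every leaf starting at a positive point ends at a negative point.

These leaves have total measure $M=\frac12\sum|m_i|$. At most $|m_i|$ of this measure can end at a negative point $p_i$, so exactly that much does. The leaves are embedded arcs with disjoint interiors. Define $\Phi(w)(a)$ to be the measure of those isotopic to $a$. Then $\Phi(w)\in X_m$.

Each such leaf follows a finite directed edge path $q$ in $\bigcup a_j$, and $q$ determines its isotopy class. The leaves following $q$ form an interval, defined by finitely many upper and lower bounds that are linear in $w$. Its length $\mu_q(w)$ is continuous in $w$. Since $\mu_q\ge0$ and $\sum_q\mu_q=M$, Scheffé's lemma shows that $w\mapsto(\mu_q(w))_q$ is continuous into $\ell^1$. So $\Phi$ is continuous.

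If $w\in K$, then at each crossing one band has measure zero, and so $\Phi(w)=w$. Thus $X_m$ is nonempty, and the inclusion of every finite subcomplex factors through a convex set. Therefore $X_m$ is contractible.

### The link condition

A vertex of $X_m$ is an admissible tree $R$. Its complement is an octagon whose corners, indexed by $\mathbb Z/8$, alternate in sign. The arcs that can be added to $R$ are the eight diagonals $d_i$ joining corners $i$ and $i+3$. Distinct diagonals $d_i,d_j$ are disjoint exactly when $j-i\in\{3,4,5\}$.

Adding disjoint diagonals always gives an admissible system: give them small weights and adjust the positive weights on $R$. So the link has vertices $d_i$, with edges joining $d_i$ to $d_{i\pm3}$ and to $d_{i+4}$.

Let $Q_i$ be the quadrilateral cut off by $d_i$. With a suitable choice of corner $0$, the edge of $X_m$ corresponding to $d_i$ has direction $(-1)^i\partial Q_i$. In the 2-cell of $R\cup\{d_i,d_j\}$, the vectors $\partial Q_i,\partial Q_j$ have norm one and inner product $-1/2$. The angle of this cell is therefore $\pi/3$ if $j=i\pm3$, and $2\pi/3$ if $j=i+4$.

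The link is thus an 8-cycle of short edges, of length $\pi/3$, together with four long edges, of length $2\pi/3$, joining opposite vertices. Consider an embedded cycle in it.

- If it has no long edge, it has eight short edges.
- If it has one long edge, it has four short edges.
- If it has at least two long edges, it has at least two short edges.

In every case its length is at least $2\pi$. By [BH, II.5.4–5.6], $X_m$ is CAT(0). ∎

## 3. Angles at infinity

Let $G$ act geometrically on a proper CAT(0) space $X$. Write $|g|$ for translation length and $Z(\cdot)$ for centralizers. If $g$ has infinite order, let $g^+$ and $g^-$ be the forward and backward endpoints of its axes.

The boundary $\partial X$ with the angular metric $\angle$ is CAT(1) [BH, II.9.13]. In particular, local geodesics of length at most $\pi$ are geodesics. A nonconstant local geodesic returning to its starting point has length at least $2\pi$.

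For commuting $g,h$, put
$$\langle g,h\rangle=\tfrac12\big(|gh|^2-|g|^2-|h|^2\big).$$
This is the inner product of their translation vectors on an invariant flat. We use the following standard facts [BH, II.6, II.7.1, II.9]. The cocompactness in (F1) is due to Ruane [Ru].

**(F1)** If $A\le G$ is free abelian of finite rank, then $\mathrm{Min}(A)=Y_A\times E_A$, where $A$ acts trivially on $Y_A$ and as a lattice on the Euclidean space $E_A$. The group $Z(A)$ preserves the splitting and acts on $E_A$ by translations. The quotient $Z(A)/A$ acts geometrically on the CAT(0) space $Y_A$. We write $Y_t$ when $A$ is generated by $t$.

**(F2)** The pairing is invariant under conjugation, and $h\mapsto\langle g,h\rangle$ is a homomorphism $Z(g)\to\mathbb R$. For commuting elements of infinite order, $\langle g,h\rangle=|g||h|\cos\angle(g^+,h^+)$.

**(F3)** For commuting $g,h\in Z(A)$, the pairing on $X$ is the sum of the pairings on $Y_A$ and $E_A$. In particular,
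$$\langle g,h\rangle_{Y_t}=\langle g,h\rangle-\langle g,t\rangle\langle h,t\rangle/|t|^2.$$

**(F4)** The subspace $\partial\mathrm{Min}(t)\subseteq\partial X$ is isometric to the spherical suspension of $\partial Y_t$, with poles $t^\pm$. Suppose $g,h\in Z(t)$ have images $\bar g,\bar h$ of infinite order modulo $t$. Then the angle at $t^+$ between the geodesics to $g^+$ and $h^+$ equals the distance $\angle(\bar g^+,\bar h^+)$ in $\partial Y_t$.

**(F5)** If $G$ is virtually free, distinct points of $\partial X$ are at distance $\pi$. Infinite-order elements with no common nontrivial power then have no common endpoint.

### Two constraints on actions of P

Now let $P$ act geometrically on $X$. Curves are essential simple closed curves up to isotopy, and "disjoint" curves are understood to be distinct. Write $T_\alpha$ for the Dehn twist about $\alpha$, and $\alpha^\pm$ for the endpoints of its axes. For disjoint $\alpha,\beta$, define
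$$\ell(\alpha)=|T_\alpha|>0,\qquad \varphi(\alpha,\beta)=\tfrac\pi2-\angle(\alpha^+,\beta^+)\in(-\tfrac\pi2,\tfrac\pi2).$$

The *type* of a curve is the pair of punctures it surrounds. The group $P$ is transitive on curves of a given type, and on disjoint pairs of given types. So $\ell$ and $\varphi$ depend only on types. If the action extends to $G\le\Gamma$, they are $G$-invariant. This includes orientation-reversing elements, since inverting both twists does not change their pairing.

The lantern relation writes $T_\alpha$ as a product of three twists, one of each type disjoint from the type $I$ of $\alpha$. Applying $\langle T_\alpha,\cdot\rangle$ gives
$$\ell(I)=\sum_{J\cap I=\emptyset}\ell(J)\sin\varphi(I,J).\tag{2}$$

Recall that the curve graph joins two curves when they are disjoint.

**Lemma 1.** *Let $(\alpha_i)$ be a path without backtracking in the curve graph, and let $s_i$ be signs. The geodesics joining the successive points $\alpha_i^{s_i}$ form a local geodesic in $\partial X$. Consequently, if $\alpha_1,\dots,\alpha_k$ is an embedded cycle and $\varepsilon_i=\pm1$ satisfy $\prod\varepsilon_i=1$, then*
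$$\sum_{i=1}^k\varepsilon_i\,\varphi(\alpha_i,\alpha_{i+1})\le(k-4)\frac\pi2.\tag{3}$$

*Proof.* The centralizer of $T_{\alpha_i}$ in $P$, modulo this twist, is $\mathrm{PMod}(S_{0,4})\cong F_2$. The images of $T_{\alpha_{i-1}}$ and $T_{\alpha_{i+1}}$ are twists about distinct curves, so they have no common nontrivial power. By (F4) and (F5), the path makes the angle $\pi$ at $\alpha_i^{s_i}$. This proves the first statement.

For the second, choose signs with $s_is_{i+1}=\varepsilon_i$. The resulting closed local geodesic has length $\sum\big(\pi/2-\varepsilon_i\varphi(\alpha_i,\alpha_{i+1})\big)$, and this is at least $2\pi$. ∎

We use two kinds of cycles. In both, the curves are boundaries of regular neighbourhoods of arcs between punctures.

- **Pentagons.** Put the punctures on the equator in any cyclic order $i,j,k,l,n$. The five equatorial arcs give a cycle with types $ij,\ kl,\ ni,\ jk,\ ln$.
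- **A hexagon.** Put $1,2,3$ on the equator and $4,5$ at the poles. Take the three equatorial arcs and the three meridians through their midpoints. They give a cycle with types $12,\ 45,\ 23,\ 45,\ 31,\ 45$.

## 4. Proofs of Theorem B, Corollary C and Theorem D

### Proof of Theorem B

An intransitive group preserves a puncture or a pair of punctures. After relabelling, it lies in $\Gamma_m$ for $m=(1,1,1,1,-4)$ or $m=(2,2,2,-3,-3)$. So 3 implies 2 by Theorem A. Clearly 2 implies 1.

Suppose that $G$ is transitive and acts geometrically on a proper CAT(0) space. Then $G$ induces a 5-cycle, which we take to be $i\mapsto i+1$ on $\mathbb Z/5$. Call the types $\{i,i+1\}$ *outer* and the types $\{i,i+2\}$ *inner*. By invariance, the length function takes one value $\ell$ on outer types and one value $\ell'$ on inner types. Likewise $\varphi$ takes one value $\theta$ on outer–outer pairs, one value $\theta'$ on inner–inner pairs, and one value $\psi$ on mixed pairs.

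Put $u=1-2\sin\theta$ and $v=1-2\sin\theta'$. Each type is disjoint from two types of its own kind and one of the other kind. So (2) gives
$$\ell u=\ell'\sin\psi,\qquad \ell'v=\ell\sin\psi,\qquad\text{and hence}\qquad uv=\sin^2\psi.$$

The outer and inner pentagons give $\theta,\theta'\le\pi/10<1/3$ by (3). Hence $u,v>1/3$ and $\psi>0$.

The cyclic order $1,2,3,5,4$ gives a pentagon with labels $\psi,\theta',\psi,\theta,\theta$. Apply (3) once with all signs positive, and once with negative signs on the two labels $\theta$. We obtain
$$2\psi+\theta'+2|\theta|\le\pi/2.\tag{4}$$
Doubling the puncture labels modulo 5 exchanges inner and outer types. So (4) also holds with $\theta$ and $\theta'$ exchanged.

In particular $\theta\le\pi/2-2\psi$, and therefore
$$\frac{1-u}2=\sin\theta\le\cos2\psi=1-2uv.$$
Thus $4uv\le1+u<4u$, so $v<1$. Symmetrically $u<1$. Hence $\theta,\theta'>0$.

By symmetry we may assume $u\le v$, so that $u\le v<3u$. Using (4) and the inequality $x\ge\sin x$ for $x\ge0$, we get
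$$\begin{aligned}
\frac\pi2&\ge2\sqrt{uv}+\frac{1-v}2+(1-u)\\
&=\frac32+\frac u2+\frac12(\sqrt v-\sqrt u)(3\sqrt u-\sqrt v)>\frac53.
\end{aligned}$$
This is false, so 1 implies 3. ∎

### Proof of Corollary C

The first statement is immediate from Theorem B.

For the second, let $r\in\Gamma$ be a rotation of order five permuting the punctures cyclically. Form $H=P\rtimes\mathbb Z$, where the generator $t$ acts as conjugation by $r$. Then $H$ is torsion-free and $t^5$ is central. The subgroup $P\times\langle t^5\rangle$ is normal of index five, and acts faithfully and geometrically on $X_m\times\mathbb R$.

If $H$ were CAT(0), then by (F1) so would be $H/\langle t^5\rangle\cong P\rtimes\langle r\rangle$. This contradicts Theorem B. ∎

### Proof of Theorem D

View $\bar B_4$ as the orientation-preserving stabilizer of puncture $5$. By invariance, types not containing $5$ have a common length $\ell$, and types containing $5$ have a common length $\ell'$. The function $\varphi$ takes one value $\theta$ on pairs of types neither of which contains $5$, and one value $\psi$ on the other pairs. Equation (2) reads
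$$\ell'=3\ell\sin\psi,\qquad \ell=\ell\sin\theta+2\ell'\sin\psi.$$
Hence $\psi>0$ and $\sin\theta=1-6\sin^2\psi$.

The hexagon gives $\psi\le\pi/6$. A pentagon gives $\theta\le\pi/2-4\psi$, so
$$1-6\sin^2\psi\le\cos4\psi=1-8\sin^2\psi\cos^2\psi.$$
Thus $\cos^2\psi\le3/4$, that is, $\psi\ge\pi/6$. It follows that $\psi=\pi/6$ and $\theta=-\pi/6$. Since $\sigma_1^2$ and $\sigma_3^2$ are twists of types $12$ and $34$, their angle is $\pi/2-\theta=2\pi/3$. ∎

We will use Theorem D in the following form.

**Lemma 2.** *Let $G$ act geometrically on a proper CAT(0) space, and let $A\le G$ be free abelian of finite rank. Suppose $\sigma_i\mapsto s_i$ defines a homomorphism $B_4\to Z(A)$ with $z=(s_1s_2s_3)^4\in A$. Suppose the induced map $\bar B_4\to Z(A)/A$ is injective with image of finite index. Then*
$$2\langle s_1,s_3\rangle+|s_1|^2=\tfrac14\langle s_1,z\rangle.$$

*Proof.* The $s_i$ are conjugate in $Z(A)$, so they translate $E_A$ by the same vector $v$. The element $z$ translates $E_A$ by $12v$ and acts trivially on $Y_A$. Hence $\langle s_1,z\rangle=12\|v\|^2$. Theorem D applied to $Y_A$, together with (F3), gives
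$$\langle s_1,s_3\rangle-\|v\|^2=-\tfrac12\big(|s_1|^2-\|v\|^2\big).$$
The formula follows. ∎

## 5. Proof of Theorem E

### 5.1 Punctured spheres and the closed surface of genus two

The group $\mathrm{Mod}(S_{0,5})$ is not CAT(0), by Theorem B. Suppose that $\mathrm{Mod}(S_{0,n})$ acts geometrically on a proper CAT(0) space, where $n\ge6$.

Let $A$ be generated by the twists about the standard nested curves enclosing punctures $1,\dots,k$, for $4\le k\le n-2$. Their complement consists of one five-punctured sphere and some thrice-punctured spheres. So Lemma 2 applies to the half-twists $\sigma_1,\sigma_2,\sigma_3$.

A twist on the sphere is the full twist of the punctures on either side of its curve. Therefore
$$\sigma_1^2=(\sigma_3\cdots\sigma_{n-1})^{n-2},\qquad z=(\sigma_5\cdots\sigma_{n-1})^{n-4}.$$
The $\sigma_j$ with $j\ge3$ are conjugate in $Z(\sigma_1)$. Putting $x=\langle\sigma_1,\sigma_3\rangle$, we obtain
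$$2|\sigma_1|^2=(n-2)(n-3)x,\qquad\langle\sigma_1,z\rangle=(n-4)(n-5)x.$$
In particular $x>0$. Lemma 2 now gives $8+2(n-2)(n-3)=(n-4)(n-5)$, which is impossible because the left side is larger.

The quotient of $\mathrm{Mod}(S_{2,0})$ by its central hyperelliptic involution is $\mathrm{Mod}(S_{0,6})$. If $\mathrm{Mod}(S_{2,0})$ were CAT(0), this quotient would act geometrically on the nonempty closed convex fixed set of the involution. So $\mathrm{Mod}(S_{2,0})$ is not CAT(0).

### 5.2 A lower bound on an angle

For the thrice-punctured torus we need one more fact about actions of $P$. Its proof uses three published results.

- **Kleiner [Kl, Theorems A and C].** Let $Y$ be a proper CAT(0) space with cocompact isometry group. The maximal dimension of a flat in $Y$ equals the maximal dimension of a quasiflat. It exceeds by one the maximal topological dimension of a compact subset of the Tits boundary.
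- **Leeb [Le, Proposition 2.1].** In the Tits boundary of a proper CAT(0) space, an isometrically embedded unit sphere that bounds no unit hemisphere is the boundary of a flat.
- **Behrstock–Hagen–Sisto [BHS, Theorem A].** A top-dimensional quasiflat in a mapping class group is at finite Hausdorff distance from a finite union of standard orthants. In particular, a two-dimensional quasiflat in $P$ lies in a bounded neighbourhood of a finite union of curve stabilizers.

The Tits metric agrees with $\angle$ at distances less than $\pi$.

**Lemma 3.** *Let $P$ act geometrically on a proper CAT(0) space $Y$. Let $\beta,\delta,\lambda,\delta',\gamma$ be a path without backtracking in the curve graph, where $\beta$ and $\gamma$ fill the surface. Suppose that $\angle(\alpha^+,\eta^+)=\pi/3$ whenever $\alpha\in\{\beta,\lambda,\gamma\}$ and $\eta$ is disjoint from $\alpha$. Then $\angle(\beta^+,\gamma^+)>2\pi/3$.*

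*Proof.* For each curve $\alpha$, put $L_\alpha=\partial\mathrm{Min}(T_\alpha)$. By (F4) and (F5), this is the suspension of a discrete set. It is closed, and it contains every geodesic of length less than $\pi$ between two of its points.

Let $\alpha\ne\alpha'$. By (F1), a ray with endpoint in $L_\alpha\cap L_{\alpha'}$ stays within bounded distance of an orbit of each of the two curve stabilizers. By properness of the action, it stays within bounded distance of an orbit of their intersection. There are three cases.

1. If $\alpha,\alpha'$ fill, their common stabilizer is finite. So $L_\alpha\cap L_{\alpha'}=\emptyset$.
2. If they cross but do not fill, there is a unique curve $\eta$ disjoint from both. The common stabilizer is virtually generated by $T_\eta$. So $L_\alpha\cap L_{\alpha'}=\{\eta^+,\eta^-\}$.
3. If they are disjoint, the common stabilizer is generated by their twists. So $L_\alpha\cap L_{\alpha'}$ is a circle, formed by two meridians of either suspension.

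Suppose for a contradiction that $\beta^+$ and $\gamma^+$ are joined by a geodesic $\tau$ of length at most $2\pi/3$.

*The geodesic $\tau$ is covered by finitely many sets $L_\alpha$.* The space $Y$ is quasi-isometric to the 2-complex $X_m$. By Kleiner's theorem, applied to both spaces, compact subsets of $(\partial Y,\angle)$ have dimension at most one. An embedded circle in a one-dimensional compact metric space is a retract of it, and so is not null-homotopic there. Small balls in $\partial Y$ are contractible, so they contain no embedded circle and are $\mathbb R$-trees. Thus embedded circles in $\partial Y$ are closed local geodesics.

By Lemma 1, the path $\rho$ through $\beta^+,\delta^+,\lambda^+,\delta'^+,\gamma^+$ is a local geodesic. Its length is $4\pi/3<2\pi$, so it is embedded. Since $\rho\ne\tau$, the union $\rho\cup\tau$ contains an embedded circle. That circle has length at least $2\pi$. It must therefore be all of $\rho\cup\tau$ and have length exactly $2\pi$, so it is an isometrically embedded unit circle.

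By dimension this circle bounds no hemisphere, so by Leeb's theorem it bounds a flat. By the theorem of Behrstock, Hagen and Sisto, the flat lies in a bounded neighbourhood of finitely many sets $\mathrm{Min}(T_\alpha)$. Its boundary, and hence $\tau$, is covered by the corresponding $L_\alpha$.

*The first $\pi/3$ of $\tau$ lies in $L_\beta$.* The intersection $\tau\cap L_\beta$ is an initial segment $[\beta^+,\xi]$, and $\xi\ne\gamma^+$ by case 1. Since the cover is finite, some $L_\alpha$ with $\alpha\ne\beta$ contains a nondegenerate segment of $\tau$ starting at $\xi$.

If $\alpha$ crosses $\beta$, then $\xi=\eta^\pm$ for a curve $\eta$ disjoint from $\beta$. If $\alpha$ is disjoint from $\beta$, then at $\xi$ the geodesic $\tau$ leaves the circle $L_\alpha\cap L_\beta$ while remaining in $L_\alpha$. In the suspension of a discrete set this can happen only at a pole, so $\xi=\alpha^\pm$. In both cases $\angle(\beta^+,\xi)$ is $\pi/3$ or $2\pi/3$. This proves the claim.

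Symmetrically, the last $\pi/3$ of $\tau$ lies in $L_\gamma$. So the midpoint of $\tau$ lies in $L_\beta\cap L_\gamma$, contradicting case 1. ∎

### 5.3 The thrice-punctured torus

Suppose $G=\mathrm{PMod}(S_{1,3})$ acts geometrically on a proper CAT(0) space $X$. In this subsection a curve and its twist are denoted by the same letter. All nonseparating twists are conjugate in $G$, and we scale so that they have length one.

**Step 1: the pairings.** Fix a nonseparating curve $a$. Cutting along $a$ gives a sphere $\Sigma$ with punctures $1,2,3,N,S$. The group $\mathrm{PMod}(\Sigma)\cong P$ has finite index in $Z(a)/\langle a\rangle$, so it acts geometrically on $Y_a$.

For $\{i,j,k\}=\{1,2,3\}$, the curves of $\Sigma$ are of the following kinds:

- curves $a_i$ surrounding $\{N,i\}$ or $\{S,i\}$, which are nonseparating in the torus;
- curves $d_i$ surrounding $\{j,k\}$;
- curves $e$ surrounding $\{N,S\}$, which bound a one-holed torus containing $a$.

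By change of coordinates, $Z(a)$ is transitive on the curves of each kind with a given index. So $x_i=\langle a,a_i\rangle$ and $y_i=\langle a,d_i\rangle$ are well defined.

Choose $a_i$ and $d_i$ disjoint. Choose a curve $b$ that misses $d_i$ and crosses each of $a$ and $a_i$ once. The chain relation gives $(a\,b\,a_i)^4=d_i$. Moreover,
$$Z(d_i)/\langle d_i\rangle\cong\mathrm{PMod}(S_{1,2})\cong\bar B_4,$$
with $a,b,a_i$ corresponding to the standard generators [So]. Lemma 2 gives
$$2x_i+1=y_i/4.$$

Next apply the lantern relation to an annulus that is bounded by $a$ and a curve $a_i$ and contains the punctures $j,k$. It writes $a\,a_i$ as a product of three twists of kinds $a_j,a_k,d_i$. Pairing with $a$ gives
$$1+x_i=x_j+x_k+y_i.$$
Together these equations say $x_1+x_2+x_3+6x_i=-3$ for every $i$. Hence $x_i=-1/3$ and $y_i=4/3$. Pairing the chain relation with $d_i$ gives $|d_i|^2=12y_i=16$.

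The lantern relation also writes $e$ as a product of twists of kinds $d_1,d_2,d_3$. So $\langle a,e\rangle=4$. We have $e=(ab')^6$ for a curve $b'$ crossing $a$ once in the one-holed torus bounded by $e$. If $t=e$, or if $t$ is a curve $d=d_i$ disjoint from $e$, then $a$ and $b'$ are conjugate in $Z(t)$. Hence $\langle e,t\rangle=12\langle a,t\rangle$, which gives $|e|^2=48$ and $\langle e,d\rangle=16$. In particular,
$$\cos\angle(a^+,e^+)=1/\sqrt3\quad\text{in }\partial X.\tag{5}$$

By (F3), on $Y_a$ we have $|e|^2=32$, $|d|^2=128/9$ and $\langle e,d\rangle=32/3$. Every curve of $\Sigma$ disjoint from $e$ is of some kind $d_i$. Therefore
$$\angle(e^+,d^+)=\pi/3\quad\text{in }\partial Y_a,\ \text{ for every curve $d$ of $\Sigma$ disjoint from }e.\tag{6}$$

**Step 2: curves crossing once.** Let $a,b$ be any two curves crossing once. Let $e=e_{ab}$ be the boundary of a regular neighbourhood of $a\cup b$. Then
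$$Z(e)/\langle e\rangle\cong\mathrm{SL}_2(\mathbb Z)\times F_2,$$
with $a,b$ generating the first factor.

Take a twist $d$ in the second factor. Its minimal set in $Y_e$ splits as $Y'\times\mathbb R$. By (F1), $\mathrm{SL}_2(\mathbb Z)$ acts geometrically on $Y'$. It acts trivially on $\mathbb R$, because its abelianization is finite. By (F5), the forward endpoints of $a$ and $b$ are at distance $\pi$ in $\partial Y'\subseteq\partial Y_e$.

By (F4), the path through $a^+,e_{ab}^+,b^+$ is a local geodesic in $\partial X$. By (5), its length is
$$s=2\arccos(1/\sqrt3)=\arccos(-1/3)<2\pi/3.$$
It is therefore a geodesic.

**Step 3: a triangle.** In $\mathbb R^2/\mathbb Z^2$, take the curves
$$a=\{y=0\},\qquad b=\{x=0\},\qquad c=\{x=y+\tfrac12\}.$$
They cross pairwise once. Their complement consists of two triangles and a hexagon. Put one puncture in each of these regions.

By Step 2, the points $a^+,b^+,c^+$ form an equilateral triangle of side $s$ and perimeter less than $2\pi$. The angles of its spherical comparison triangle have cosine $\cos s/(1+\cos s)=-1/2$. By the CAT(1) inequality, its angle at $a^+$ is at most $2\pi/3$. The two sides at $a^+$ pass through the forward endpoints of $\beta=e_{ab}$ and $\gamma=e_{ac}$. So (F4) gives
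$$\angle(\beta^+,\gamma^+)\le2\pi/3\quad\text{in }\partial Y_a.\tag{7}$$

In $\Sigma$, the curves $b,c$ become arcs from $N$ to $S$ that cross once, and $\beta,\gamma$ bound their regular neighbourhoods. The three components of the complement of these arcs are once-punctured discs. Hence the arcs are in minimal position, and no essential curve misses both. So $\beta$ and $\gamma$ fill $\Sigma$.

Form an arc $l$ by following $b$ from $N$ to the crossing, and then following $c$ to $S$. After an isotopy, $l$ and $b$ have disjoint interiors and cobound a disc containing just the puncture of one triangle. Similarly, $l$ and $c$ cobound a disc containing just the puncture of the other triangle.

Let $\lambda$ bound a regular neighbourhood of $l$. Let $\delta$ be the curve surrounding the two punctures on the other side of $l\cup b$, and let $\delta'$ be the corresponding curve for $l\cup c$. Then $\beta,\delta,\lambda,\delta',\gamma$ is a path without backtracking in the curve graph of $\Sigma$.

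The curves $\beta,\lambda,\gamma$ all surround $\{N,S\}$. By (6), Lemma 3 applies to $Y_a$, and it contradicts (7). Hence $\mathrm{PMod}(S_{1,3})$ is not CAT(0).

### 5.4 Conclusion

The centre of $A(D_4)$ is infinite cyclic, and the quotient by it is $\mathrm{PMod}(S_{1,3})$ [So]. By (F1) and §5.3, $A(D_4)$ is not CAT(0).

Suppose that $g=1$ and $n\ge3$, or $g=2$ and $n\ge1$, or $g\ge3$. Then $S_{g,n}$ has a multicurve, possibly empty, whose complement consists of one copy of $S_{1,3}$ and some thrice-punctured spheres. Let $A\le\mathrm{Mod}(S_{g,n})$ be generated by the twists about its components. The group $Z(A)/A$ contains $\mathrm{PMod}(S_{1,3})$ with finite index. By (F1) and §5.3, $\mathrm{Mod}(S_{g,n})$ is not CAT(0). Together with §5.1, this covers all the negative cases.

Finally, $\mathrm{Mod}(S_{g,n})$ is finite or virtually free when $g=0$ and $n\le4$, and when $g=1$ and $n\le1$. These groups act geometrically on trees. The remaining group $\mathrm{Mod}(S_{1,2})\cong\bar B_4\times\mathbb Z/2$ is CAT(0) by [Bra] or Theorem A. ∎

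Theorem B leaves open whether a finite-index subgroup of $\Gamma$ that does not contain $P$ can be both CAT(0) and transitive on the punctures.
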